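\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\newcommand{\NM}{\overline{NM}_{1}}
\newcommand{\NE}{\overline{NE}_{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{A Cone Theorem for Nef Curves without Enlargement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a cone theorem for the cone of nef curves itself. On any $\Q$-factorial complex projective variety its $K_X$-negative extremal rays are rational and discrete, apart from those on faces of one explicit kind, modelled on an example of Cutkosky. We determine exactly the birational classes in which this exception is needed. It is never needed for surfaces, and it is needed on some model of a threefold if and only if the threefold is ruled.
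\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a uniruled complex projective variety. The ways in which $X$ can be fibered by rationally connected varieties are reflected in the cone $\NM(X)$ of nef curve classes, those that are non-negative on all effective divisors. By \cite{bdpp} this is the closed cone generated by movable curves. Our aim is to describe its $K_X$-negative extremal rays.

The known cone theorems for nef curves go back to Batyrev \cite{batyrev} and Araujo \cite{araujo}. They concern a larger cone.

\begin{thrm}[\cite{lehmann}, Theorem 1.3] \label{lehmann}
For a dlt pair $(X,\Delta)$ one has
\[
\NE(X)_{K_X+\Delta\geq 0}+\NM(X)=\NE(X)_{K_X+\Delta\geq 0}+\overline{\sum \R_{\geq 0}[C_i]},
\]
where the $C_i$ are countably many $(K_X+\Delta)$-negative movable curves. Any accumulation point of their rays lies on a common supporting hyperplane of $\NM(X)$ and $\NE(X)_{K_X+\Delta\geq 0}$.
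\end{thrm}

For klt pairs, Das \cite{das} used Birkar's boundedness theorem \cite{birkar} to remove the closure and to confine accumulation to $(K_X+\Delta)^\perp$, as Batyrev had conjectured. For dlt pairs, Wu \cite{wu} removed the closure and, using \cite{xu}, showed that the $C_i$ can be taken rational. Curves moving in higher codimension are treated in \cite{choigongyo}. All of these results keep the summand $\NE(X)_{K_X+\Delta\geq 0}$ on the left. That summand can absorb negative extremal rays of $\NM(X)$, and the theorems say nothing about the absorbed rays.

Without the enlargement, the statement one would like is:
\begin{itemize}
\item[$(*)$] \emph{The $K_X$-negative extremal rays of $\NM(X)$ are rational and accumulate only along $K_X^\perp$.}
\end{itemize}
Lehmann suggested that such a statement might hold for surfaces, and showed that it fails for a threefold of Cutkosky (\cite{cutkosky}; \cite{lehmann}, Remark 4.8 and Example 4.9). This threefold is a $\mathbb{P}^1$-bundle $f\colon X\to Z$ over an abelian surface, with a negative section $E$. The fibers of $X\setminus E$ are affine lines, and $f_*$ identifies the face of $\NM(X)$ orthogonal to $E$ with the round cone $\NM(Z)$. We show that every failure of $(*)$ has this form.

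From now on $X$ is normal, projective and $\Q$-factorial. For a reduced divisor $E$, possibly zero, $E^\perp\subset N_1(X)$ denotes the subspace orthogonal to every component of $E$. Fibrations $f\colon X\dashrightarrow Z$ and the maps $f_*$ are defined in Section \ref{prelim}.

\begin{defn} \label{cutface}
The face $\NM(X)\cap E^\perp$ is a \emph{Cutkosky face} if there is a fibration $f\colon X\dashrightarrow Z$, with rationally connected general fibers and $2\leq \dim Z<\dim X$, such that:
\begin{enumerate}
\item $f_*$ is injective on $E^\perp$, so that it embeds the face in $\NM(Z)$.
\item Let $Y\to X$ be a log resolution of $(X,E)$ that resolves $f$, and let $E_Y$ be the reduced sum of the strict transform of $E$ and the exceptional divisors. Then $K_Y+E_Y$ is not pseudo-effective on a very general fiber of $Y\to Z$.
\end{enumerate}
\end{defn}

\begin{thrm} \label{main}
Let $\Delta$ be an effective $\R$-divisor on $X$. There are countably many $(K_X+\Delta)$-negative rational extremal rays $R_i$ and countably many Cutkosky faces $\Sigma_j$ such that
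\[
\NM(X)=\NM(X)_{K_X+\Delta\geq 0}+\sum R_i+\sum \Sigma_j .
\]
The rays $R_i$ accumulate only along $(K_X+\Delta)^\perp$. Every other $(K_X+\Delta)$-negative extremal ray $R$ lies on a Cutkosky face, for which $E$ and $f$ can be chosen so that $f_*R$ is extremal in the rational linear section $\NM(Z)\cap f_*(E^\perp)$.
\end{thrm}

No closure is taken, and $(X,\Delta)$ need not be log canonical. The next result shows that the exceptional faces have been correctly identified.

We say that $X$ is of \emph{Cutkosky type} if some smooth projective model $Y$ carries a reduced simple normal crossing divisor $E$ and a surjective morphism $g\colon Y\to Z$ with the following properties. The base $Z$ is smooth and projective, $2\leq\dim Z<\dim Y$, and the fibers are connected. On a very general fiber $F$, the divisor $E|_F$ is big and $K_F+E|_F$ is not pseudo-effective.

\begin{thrm} \label{criterion}
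The following are equivalent:
\begin{enumerate}
\item $(*)$ holds on every normal $\Q$-factorial projective model of $X$.
\item $(*)$ holds on every smooth projective model of $X$.
\item $X$ is not of Cutkosky type.
\end{enumerate}
These conditions hold for all surfaces. They hold for a threefold if and only if it is not ruled.
\end{thrm}

For example, a smooth cubic threefold is rationally connected and irrational \cite{cg}, hence not ruled, so $(*)$ holds on all of its blow-ups. On a smooth surface the rays are spanned by movable curves (Proposition \ref{surfaces}), which settles Lehmann's question.

For the enlarged cone we obtain two strengthenings of the accumulation statement in Theorem \ref{lehmann}.

\begin{cor} \label{dlt}
Let $(X,\Delta)$ be a $\Q$-factorial dlt pair, and let $\mathcal{C}=\NE(X)_{K_X+\Delta\geq 0}+\NM(X)$.
\begin{enumerate}
\item Suppose that extremal rays of $\NM(X)$, whether or not they are extremal in $\mathcal{C}$, accumulate at a point $\alpha\in\partial\mathcal{C}$. Then every supporting hyperplane of $\mathcal{C}$ at $\alpha$ contains a non-zero class of $\NE(X)_{K_X+\Delta\geq 0}$.
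\item If $X$ is not of Cutkosky type, the $(K_X+\Delta)$-negative extremal rays of $\mathcal{C}$ accumulate only along $(K_X+\Delta)^\perp$.
\end{enumerate}
\end{cor}

In dimension three we also have finiteness for the exceptional part of the cone.

\begin{thrm} \label{threefolds}
Suppose that $\dim X=3$ and that $\alpha\in\NM(X)$ is $K_X$-negative. There are a fibration $f\colon X\dashrightarrow Z$ with rationally connected general fibers and $\dim Z\leq 2$, prime divisors $E_1,\dots,E_k$, and a neighborhood $U$ of $\alpha$ such that
\[
\NM(X)\cap U=\{\beta\in U \mid f_*\beta\in\NM(Z),\ E_j\cdot\beta\geq 0 \text{ for all } j\}.
\]
If $-K_X$ is big, finitely many such fibrations and divisors cut out all of $\NM(X)$.
\end{thrm}

Two points are left open. When $\dim X\geq 3$ we prove that the rays $R_i$ are rational, but not that each contains a movable curve. When $\dim X\geq 4$ we do not know whether the Cutkosky faces can be chosen locally finite on the negative side.

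The proofs use neither the minimal model program nor boundedness of Fano varieties. Given a $K_X$-negative nef class $\alpha$, the theorem of Campana and P\u{a}un \cite{cp19} turns the $\alpha$-positive part of the tangent sheaf into a fibration $f$. We show that all but finitely many prime divisors $D$ lie within distance $O(D\cdot\alpha)$ of a pseudo-effective class pulled back from the base. If $f_*\alpha=0$, or if the base has dimension at most one, it follows that there are no other extremal rays near $\alpha$. Otherwise we repeat the construction inside the fibers of $f$ for each nearby extremal ray, and find a Cutkosky face containing it.

Our count of jets along leaves follows \cite{bm} and \cite{cp19}, and the device of differentiating the equation of a divisor comes from \cite{eln}. Nakayama \cite{nakayama} and Boucksom \cite{boucksom} proved that the pseudo-effective cone is locally polyhedral away from the cone of movable divisors. A fibration attached to a pseudo-effective divisor is constructed in \cite{lehmann14}, and is applied to the enlarged cone in \cite{wu}.

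\section{Preliminaries} \label{prelim}

We work over $\mathbb{C}$, and fix dual norms on $N^1(X)$ and $N_1(X)$. A set of rays \emph{accumulates} at a class $\alpha\neq 0$ if every neighborhood of $\alpha$ meets infinitely many of them. The cone $\NM(X)$ is closed and contains no line, so each of its elements is a finite sum of classes on extremal rays.

Let $\pi\colon Y\to X$ be a resolution. As $X$ is $\Q$-factorial, there is a push-forward $\pi_*\colon N^1(Y)\to N^1(X)$, whose kernel is spanned by the exceptional divisors. Its dual $\pi^*\colon N_1(X)\to N_1(Y)$ preserves nefness. For a divisor $D$ on $Y$ and $\alpha\in N_1(X)$ we write $D\cdot\alpha$ for $D\cdot\pi^*\alpha=\pi_*D\cdot\alpha$.

A \emph{fibration} is a dominant rational map $f\colon X\dashrightarrow Z$ to a smooth projective variety such that $\mathbb{C}(Z)$ is algebraically closed in $\mathbb{C}(X)$ and no prime divisor of $X$ has image of codimension at least $2$. By flattening, the last condition can always be arranged by blowing up $Z$. A \emph{model} of $f$ is a resolution $\pi\colon Y\to X$ such that $g=f\circ\pi$ is a morphism. A prime divisor is \emph{horizontal} if it dominates $Z$, and \emph{vertical} otherwise. It is \emph{$g$-exceptional} if its image has codimension at least $2$, in which case it is also $\pi$-exceptional. We set
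\[
f^*=\pi_*g^*\colon N^1(Z)\to N^1(X),\qquad f_*=g_*\pi^*\colon N_1(X)\to N_1(Z).
\]
These maps are dual, defined over $\Q$ and independent of the model, and $f_*$ preserves nefness.

There are only countably many numerical classes of prime divisors on $Y$. Hence a very general fiber $F$ of $g$ has the property that every pseudo-effective class on $Y$ restricts to a pseudo-effective class on $F$.

Let $\cF=\ker dg\subset T_Y$ and $K_{\cF}=-c_1(\cF)$, and put $K_f=\pi_*K_{\cF}$. We use slopes of torsion-free sheaves with respect to a nef class. Harder--Narasimhan filtrations exist, and $\mu_{\max}$ and $\mu_{\min}$ are additive under reflexive tensor products, even for classes on the boundary of the cone \cite{gkp}. For $\alpha\in\NM(X)$ we call $f$ \emph{$\alpha$-positive} if $\cF\neq 0$ and $\mu_{\min}(\cF)>0$ with respect to $\pi^*\alpha$. This does not depend on the model, because corresponding saturated subsheaves on two models have first Chern classes with the same image in $N^1(X)$. It implies $K_f\cdot\alpha<0$.

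We need two results of Campana and P\u{a}un.

\begin{thrm}[\cite{cp19}, Theorem 1.1] \label{algebraicity}
Let $\cF$ be a foliation on a smooth projective variety. If $\mu_{\min}(\cF)>0$ with respect to some nef curve class, then $\cF$ has algebraic leaves, and the closure of a general leaf is rationally connected.
\end{thrm}

\begin{thrm}[\cite{cp15}, Theorem 2.11; see also \cite{acss}, Lemma 5.1] \label{weakpos}
Let $g\colon Y\to Z$ be a surjective morphism of smooth projective varieties with connected fibers, and let $\cF=\ker dg$. Let $\Theta$ be a divisor with simple normal crossing support and coefficients in $[0,1]$. If $K_Y+\Theta$ is pseudo-effective on a very general fiber, then $K_{\cF}+\Theta$ is pseudo-effective.
\end{thrm}

Real coefficients are allowed here, as one sees by approximating them from above by rational numbers.

\begin{lem} \label{existence}
Let $f_0\colon X\dashrightarrow Z_0$ be a fibration and $\alpha$ a nef class with $K_{f_0}\cdot\alpha<0$. There is an $\alpha$-positive fibration $f\colon X\dashrightarrow Z$ such that
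\[
\dim Z\geq\dim Z_0,\qquad \ker f_*\subset\ker f_{0*},\qquad K_f\cdot\alpha\leq K_{f_0}\cdot\alpha .
\]
In particular, taking $Z_0$ to be a point, every $K_X$-negative nef class $\alpha$ admits an $\alpha$-positive fibration with $K_f\cdot\alpha\leq K_X\cdot\alpha$.
\end{lem}

\begin{proof}
Let $\cF_0$ be the foliation on a model of $f_0$. Let $\cF$ be the largest term of its Harder--Narasimhan filtration with $\mu_{\min}>0$, which exists since $\cF_0$ has positive degree. Subsheaves of $\cF_0/\cF$ have non-positive degree. Hence $K_{\cF}\cdot\alpha\leq K_{\cF_0}\cdot\alpha$, and the linear map $\cF\otimes\cF\to\cF_0/\cF$ induced by the Lie bracket is zero.

Thus $\cF$ is a foliation, and by Theorem \ref{algebraicity} it comes from a fibration $f$. We have $f_0=h\circ f$ for a dominant map $h\colon Z\dashrightarrow Z_0$. The map $f$ sends points of codimension one to points of codimension at most one, where $h$ is defined. So $f_0^*=f^*h^*$, which gives the inclusion of kernels.
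\end{proof}

\section{Divisors along a Positive Fibration} \label{divisors}

The geometric input to the cone theorem is Proposition \ref{local}, which we prove in this section. Fix a nef class $\alpha$, an $\alpha$-positive fibration $f$, and a model $Y$ of $f$. Let $F$ be a very general fiber of $g$. It is rationally connected by Theorem \ref{algebraicity}. Fix a very ample divisor $H$ on $Y$ and put
\[
r=\dim F,\qquad \mu=\mu_{\min}(\cF),\qquad \ell=H^{r-1}\cdot F .
\]
For a prime divisor $D$, the integer $D\cdot\ell$ is positive if $D$ is horizontal and zero otherwise.

\begin{lem} \label{jets}
Let $L$ be an effective divisor on $Y$. The image of $H^0(Y,L)\to H^0(F,L|_F)$ has dimension at most $2(1+2L\cdot\alpha/\mu)^r$.
\end{lem}

\begin{proof}
Put $\mathcal{V}_0=H^0(Y,L)\otimes\cO_Y$. Outside a subset of codimension $2$ the sheaf $\cF$ is a subbundle, and there we can take jets of sections along its leaves. For $k\geq 1$ let $\mathcal{V}_k\subset\mathcal{V}_0$ be the saturated subsheaf extending the kernel of the map to leafwise $(k-1)$-jets. Taking the leading term gives injections
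\[
\mathcal{V}_k/\mathcal{V}_{k+1}\hookrightarrow(\operatorname{Sym}^k\cF^*)^{**}\otimes\cO_Y(L).
\]
So this quotient has rank $\rho_k\leq\binom{k+r-1}{r-1}$ and degree at most $\rho_k(L\cdot\alpha-k\mu)$.

The sheaves $\mathcal{V}_k$ stabilize to a sheaf $\mathcal{V}_\infty$. Its fiber at a very general point consists of the sections vanishing on the fiber of $g$ through that point. The dimension to be bounded is therefore $\rho=\sum\rho_k$. The sheaf $\mathcal{V}_0/\mathcal{V}_\infty$ is globally generated, so its degree is non-negative. With $t=L\cdot\alpha/\mu$ this gives $\sum k\rho_k\leq t\rho$. Hence the terms with $k>2t$ contribute at most $\rho/2$ to $\sum\rho_k$, and
\[
\rho\leq 2\binom{\lfloor 2t\rfloor+r}{r}\leq 2(1+2t)^r. \qedhere
\]
\end{proof}

\begin{lem} \label{degree}
There is a constant $c>0$ such that $D\cdot\ell\leq c(1+D\cdot\alpha)$ for every reduced divisor $D$ on $Y$. Consequently $D\cdot\ell\leq 2c\,D\cdot\alpha$ for all but finitely many prime divisors $D$.
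\end{lem}

\begin{proof}
Fix a very ample divisor $B$ such that $T_Y(B)$ is globally generated and $H^1(Y,B)=0$. The sheaf of differential operators of order at most one on $\cO_Y(D)$ is an extension of $T_Y$ by $\cO_Y$. So every section of $T_Y(B)$ is the symbol of an operator $\cO_Y(D)\to\cO_Y(D+B)$. Choose a symbol that is generically transverse to each component of $D$, and apply the operator to the equation of $D$. As $D$ is reduced, we obtain a section $s_1$ of $M=D+B$ that vanishes on no component of $D$. Let $s_0$ be a non-zero section of $M$ vanishing on $D$.

Take $F$ very general with respect to these choices. Then $s_0|_F\neq 0$, the divisor $D|_F$ is reduced, and $s_1$ vanishes on none of its components. Choose $t_0,\dots,t_r\in H^0(Y,H)$ defining a finite morphism $F\to\mathbb{P}^r$. Put $\kappa=1+2(1+H\cdot\alpha)/\mu$, fix an integer $a\geq 2\,r!\,\kappa^r$, and let $b=\lceil a(1+M\cdot\alpha)\rceil$. Note that $a$ does not depend on $D$.

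The divisor $L=aM+bH$ satisfies $L\cdot\alpha\leq b(1+H\cdot\alpha)$. By Lemma \ref{jets}, its sections span a space of dimension at most $2\kappa^rb^r$ on $F$. On the other hand, there are $(a+1)\binom{b+r}{r}>2\kappa^rb^r$ monomials of degree $a$ in $s_0,s_1$ and degree $b$ in the $t_i$. So on $F$ there is a relation
\[
\sum_{i=0}^{e}P_i(t_0,\dots,t_r)\,s_1^is_0^{a-i}=0,
\]
where the $P_i$ are forms of degree $b$ and $P_e\neq 0$. After dividing by $s_0^{a-e}$, we see that the non-zero section $P_e(t_0,\dots,t_r)$ of $bH|_F$ vanishes on $D|_F$. Thus $D\cdot\ell\leq b\,H\cdot\ell$, which proves the first assertion.

Suppose that $m$ distinct prime divisors violate the second inequality. They are horizontal, and their sum $D$ satisfies $D\cdot\ell\leq c+\frac12D\cdot\ell$. Hence $m\leq D\cdot\ell\leq 2c$.
\end{proof}

Define a linear map $\Pi\colon N^1(Y)\to N^1(Z)$ by
\begin{equation} \label{Pi}
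\Pi(D)=\frac{g_*(D\cdot H^r)}{H^r\cdot F}.
\end{equation}
It preserves pseudo-effectivity, kills $g$-exceptional divisors, and satisfies $\Pi\circ g^*=\mathrm{id}$.

\begin{lem} \label{distance}
There are a constant $c'$ and a finite set $\mathcal{G}$ of vertical prime divisors on $Y$, both independent of $\alpha$, such that every prime divisor $D\notin\mathcal{G}$ on $Y$ satisfies
\[
\|\pi_*D-f^*\Pi(D)\|\leq c'\,D\cdot\ell .
\]
\end{lem}

\begin{proof}
The class $D|_F$ is pseudo-effective, so its norm is bounded by a fixed multiple of $D\cdot\ell$. This suffices if $Z$ is a point, so assume $\dim Z\geq 1$.

Let $Q$ run over the finitely many prime divisors of $Z$ over whose generic point $g$ is not smooth. Let $\mathcal{G}=\{G_j\}$ be the set of prime divisors mapping onto some $Q$, and let $m_j$ be the multiplicity of $G_j$ in $g^*Q$. Take a general complete intersection curve $T\subset Z$ of very ample divisors, and cut $g^{-1}(T)$ by $r-1$ general members of $|H|$. This gives a smooth surface $S\to T$ with connected fibers, disjoint from the $g$-exceptional divisors. Put $\ell_j=G_j\cdot S$. For each $Q$,
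\[
\sum_{g(G_j)=Q}m_j\ell_j=(Q\cdot T)\,\ell .
\]
Since $D\neq G_j$ and $S$ is a product of nef classes, $D\cdot\ell_j\geq 0$. So the $D\cdot\ell_j$ are also bounded by a fixed multiple of $D\cdot\ell$.

It remains to show that the linear map $\pi_*-f^*\Pi$ factors through $N\mapsto(N|_F,(N\cdot\ell_j)_j)$. The kernel of the latter is a rational subspace, so let $N$ be a $\Q$-divisor in it. The smooth fibers of $g$ are rationally connected and $N$ is numerically trivial on them. Hence $N$ is $\Q$-linearly equivalent to a vertical divisor, and
\[
N\sim_{\Q}g^*P+\sum a_jG_j+(\text{$g$-exceptional divisors})
\]
for some $P$ and $a_j$. The equations $N\cdot\ell_j=0$ give $(\sum a_jG_j|_S)^2=0$. By Zariski's lemma on $S\to T$, the ratio $a_j/m_j$ depends only on $g(G_j)$. So $N$ is a pullback from $Z$ modulo $g$-exceptional divisors, and $\pi_*-f^*\Pi$ kills both kinds of class.
\end{proof}

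We identify prime divisors on $X$ with their strict transforms on $Y$.

\begin{prop} \label{local}
Only finitely many prime divisors $D$ on $X$ satisfy $D\cdot\alpha=0$ and are either horizontal or in $\mathcal{G}$. Let $E$ be their sum. There is an $\epsilon>0$ such that $\alpha+v$ is nef whenever $\|v\|\leq\epsilon$, the class $f_*v$ is nef, and $v$ is non-negative on every component of $E$.
\end{prop}

\begin{proof}
Let $\mathcal{S}$ be the finite set of prime divisors on $X$ that lie in $\mathcal{G}$ or satisfy $D\cdot\ell>2c\,D\cdot\alpha$. The components of $E$ are exactly the members of $\mathcal{S}$ orthogonal to $\alpha$. So for small $\epsilon$ the class $\alpha+v$ is non-negative on $\mathcal{S}$. For any other prime divisor $D$, Lemma \ref{distance} gives
\[
D\cdot(\alpha+v)\geq D\cdot\alpha+\Pi(D)\cdot f_*v-2cc'\|v\|\,D\cdot\alpha .
\]
This is non-negative as soon as $2cc'\epsilon\leq 1$.
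\end{proof}

\section{The Cone of Nef Curves}

In the next two lemmas $f\colon X\dashrightarrow Z$ is $\alpha$-positive, and $E$ is the divisor of Proposition \ref{local}. For $v\in E^\perp\cap\ker f_*$ and small $t$, both classes $\alpha\pm tv$ are nef. Therefore
\begin{equation} \label{kernel}
E^\perp\cap\ker f_*\subset\R\alpha\quad\text{if $\alpha$ is extremal in }\NM(X).
\end{equation}

\begin{lem} \label{isolated}
Suppose that $f_*\alpha=0$ or $\dim Z\leq 1$. Then some neighborhood of $\alpha$ meets no extremal ray of $\NM(X)$ except possibly $\R_{\geq 0}\alpha$. If this ray is extremal, it is rational.
\end{lem}

\begin{proof}
Let $\beta$ be a nef class near $\alpha$. If $f_*\alpha\neq 0$ then $Z$ is a curve, and we rescale $\beta$ slightly so that $f_*\beta=f_*\alpha$. In either case $v=2(\beta-\alpha)$ satisfies the conditions of Proposition \ref{local}. Thus $2\beta=\alpha+(\alpha+v)$ is a sum of nef classes. If $\beta$ is extremal, it is therefore proportional to $\alpha$.

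Now let $\alpha$ be extremal. If $f_*\alpha=0$, then $\R\alpha=E^\perp\cap\ker f_*$ by \eqref{kernel}. Otherwise \eqref{kernel} shows that $E^\perp$ injects into the line $N_1(Z)$, so $\R\alpha=E^\perp$. Both subspaces are rational.
\end{proof}

\begin{lem} \label{lifted}
Suppose that $\alpha$ is extremal, $f_*\alpha\neq 0$ and $\dim Z\geq 2$. Then $E$ and $f$ define a Cutkosky face containing $\alpha$, and $f_*\alpha$ is extremal in $\NM(Z)\cap f_*(E^\perp)$.
\end{lem}

\begin{proof}
Condition (1) of Definition \ref{cutface} follows from \eqref{kernel}. On a log resolution $Y$ we have
\[
(K_{\cF}+E_Y)\cdot\alpha=K_f\cdot\alpha<0,
\]
so condition (2) follows from Theorem \ref{weakpos}.

Suppose that $f_*\alpha=f_*v+f_*v'$, where $v,v'\in E^\perp$ have nef images. By injectivity $\alpha=v+v'$. For small $t>0$ the classes $\alpha+tv$ and $\alpha+tv'$ are nef by Proposition \ref{local}, and their sum is $(2+t)\alpha$. Hence $v$ and $v'$ are proportional to $\alpha$.
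\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call an extremal ray $\R_{\geq 0}\beta$ \emph{lifted} if there is a $\beta$-positive fibration $f\colon X\dashrightarrow Z$ with $f_*\beta\neq 0$ and $\dim Z\geq 2$. Lemma \ref{lifted} gives the last assertion of the theorem for lifted rays. Let the $R_i$ be the $(K_X+\Delta)$-negative extremal rays that are not lifted. They are $K_X$-negative because $\Delta$ is effective, so they are rational by Lemmas \ref{existence} and \ref{isolated}. In particular there are countably many. There are also only countably many Cutkosky faces, as each is cut out by a rational subspace. The equality of cones follows by writing a nef class as a sum of extremal classes.

Suppose that the $R_i$ accumulate at a class $\alpha\notin(K_X+\Delta)^\perp$. Then $\alpha$ is nef and $K_X$-negative, so there is an $\alpha$-positive fibration $f\colon X\dashrightarrow Z$. By Lemma \ref{isolated} we must have $f_*\alpha\neq 0$ and $\dim Z\geq 2$. Let $\beta\in R_i$ be close enough to $\alpha$ that $K_f\cdot\beta<0$ and $f_*\beta\neq 0$. Applying Lemma \ref{existence} to $f$ and $\beta$, we find a $\beta$-positive fibration $f'\colon X\dashrightarrow Z'$ with $\dim Z'\geq 2$ and $f'_*\beta\neq 0$. So $R_i$ is lifted, a contradiction.
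\end{proof}

\begin{proof}[Proof of Corollary \ref{dlt}(1)]
Let $D$ be non-negative on $\mathcal{C}$ with $D\cdot\alpha=0$. In particular $D$ is pseudo-effective. Suppose that $D$ is positive on $\NE(X)_{K_X+\Delta\geq 0}\setminus\{0\}$. By duality $D$ is the sum of an ample class and a non-negative multiple of $K_X+\Delta$. The multiple is not zero since $D\cdot\alpha=0$, so after rescaling $D=K_X+\Delta+A$ with $A$ ample. Moving a small multiple of $\Delta$ into $A$, we may assume that $(X,\Delta)$ is klt.

Now $K_X\cdot\alpha<0$. Take an $\alpha$-positive fibration $f$ with $K_f\cdot\alpha\leq K_X\cdot\alpha$, and a model $Y$ that is a log resolution of $(X,\Delta)$. Write $K_Y+\Gamma=\pi^*(K_X+\Delta)+G'$, where $(Y,\Gamma)$ is klt and $G'$ is effective and exceptional. Choose a small effective exceptional divisor $G$ with $\pi^*A-G$ ample. Then choose a small ample $\Q$-divisor $A_Z$ on $Z$ such that $\pi^*A-G-g^*A_Z$ is still ample. Let $A'$ be a general effective representative of this class with small coefficients, and put $\Theta=\Gamma+G+A'$. The divisor
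\[
K_Y+\Theta\equiv\pi^*D+G'-g^*A_Z
\]
is pseudo-effective on a very general fiber. By Theorem \ref{weakpos},
\[
0\leq(K_{\cF}+\Theta)\cdot\alpha\leq(K_Y+\Theta)\cdot\alpha=-A_Z\cdot f_*\alpha .
\]
So $f_*\alpha=0$, and Lemma \ref{isolated} rules out accumulation at $\alpha$.
\end{proof}

A surface has no Cutkosky faces, so it satisfies $(*)$. A variant of Artin's contraction argument \cite{artin} supplies curves on the rays.

\begin{prop} \label{surfaces}
On a smooth projective surface $X$, every $K_X$-negative rational ray of $\NM(X)$ is spanned by an irreducible movable curve.
\end{prop}

\begin{proof}
Let $P$ be a nef divisor spanning the ray. If $P^2=0$, then Riemann--Roch shows that $|mP|$ has a non-zero moving part $M$ for $m\gg0$, and $P\cdot M=0$. By the Hodge index theorem, each component of a general member of $|M|$ spans the ray.

Suppose that $P^2>0$. After replacing $P$ by a multiple, we can write $P=A+G$ with $A$ ample, $G$ effective and $P\cdot G=0$. Multiplying again, we may assume that $A+N$ is very ample and $H^1(X,A+N)=0$ for all $N\in\Pic^0(X)$. Since $(K_X+G)\cdot P<0$, Serre duality gives $H^2(X,-G)=0$. So $H^1(\cO_X)\to H^1(\cO_G)$ is surjective, and hence so is $\Pic^0(X)\to\Pic^0(G)$. As $P$ has degree zero on each component of $G$, some $P+N$ is trivial on $G$. A trivializing section lifts to $X$, so $P+N$ has no base points on $G$. It has none elsewhere because $A+N$ is very ample. Since $P+N$ is big, a general member of $|P+N|$ is irreducible.
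\end{proof}

\section{Varieties of Cutkosky Type}

We now reproduce Cutkosky's example in every birational class of Cutkosky type. The idea is to make $E$ very negative by blowing up its intersection with a divisor of high degree pulled back from the base.

\begin{prop} \label{construction}
If $X$ is of Cutkosky type, then on some smooth projective model $X'$ the $K_{X'}$-negative extremal rays of $\NM(X')$ accumulate at a $K_{X'}$-negative class.
\end{prop}

\begin{proof}
Take $g\colon Y\to Z$ and $E$ as in the definition. Let $S$ be the blow-up of $\mathbb{P}^2$ at nine very general points, which has infinitely many $(-1)$-curves. Since $\dim Z\geq 2$, after blowing up $Z$ we may assume that it has a surjective morphism to $S$. We modify $Y$ accordingly, without changing the general fiber. A class on $S$ is pseudo-effective if and only if its pullback to $Z$ is, so $\NM(Z)$ is not polyhedral. Fix a very ample divisor $H_Z$. Then the compact convex set
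\[
\Lambda=\{\gamma\in\NM(Z)\mid H_Z\cdot\gamma=1\}
\]
has infinitely many extreme points.

Discard the vertical components of $E$, and write $E=\sum E_j$. Choose $H$ on $Y$ so that $H$ and all $H-E_j$ are very ample. Put $r=\dim F$ and $d=H^r\cdot F$, and define $\Pi$ by \eqref{Pi}. Its dual $\sigma\colon N_1(Z)\to N_1(Y)$ preserves nefness, and $g_*\circ\sigma=\mathrm{id}$. Since $K_F+E|_F$ is not pseudo-effective, there is a nef class $\lambda$ on $Y$, coming from $F$, with $g_*\lambda=0$ and $(K_Y+E)\cdot\lambda<0$. By compactness we can fix $t>0$, and then $c>0$, such that the nef classes $\beta_\gamma=\sigma(\gamma)+t\lambda$ satisfy
\[
(K_Y+E)\cdot\beta_\gamma\leq -1,\qquad E\cdot\beta_\gamma\leq c\qquad\text{for all }\gamma\in\Lambda .
\]

Take an integer $N\geq cd$ and a general $A\in|NH_Z|$. Put $W_j=E_j\cap g^{-1}(A)$. By Bertini's theorems $W_j$ is irreducible and generically reduced, and $E$ is smooth at its generic point. Let $p\colon X'\to Y$ be a smooth projective model, isomorphic to $Y$ over $Y\setminus g^{-1}(A)$, on which each valuation $\operatorname{mult}_{W_j}$ is given by a prime divisor $G_j$. Define $\beta'_\gamma\in N_1(X')$ by
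\[
p_*\beta'_\gamma=\beta_\gamma,\qquad G_j\cdot\beta'_\gamma=E_j\cdot\beta_\gamma,
\]
together with the condition that it vanish on all other $p$-exceptional divisors. Then $\beta'_\gamma$ is orthogonal to each component of the strict transform $E'$ of $E$. Each $G_j$ has discrepancy one, so
\[
K_{X'}\cdot\beta'_\gamma=(K_Y+E)\cdot\beta_\gamma\leq -1 .
\]

We claim that $\beta'_\gamma$ is nef. It remains to test the strict transform $D'$ of a prime divisor $D\not\subset E$. Let $m_j=\operatorname{mult}_{W_j}D$. The cycle classes $D\cdot E_j-m_jW_j$ and $D\cdot(H-E_j)$ are effective. Moreover $g_*(W_j\cdot H^{r-1})$ is a positive integer multiple of $A$. Intersecting with $H^{r-1}$, pushing forward and pairing with $\gamma$, we find
\[
m_jN\leq d\,\Pi(D)\cdot\gamma\leq d\,D\cdot\beta_\gamma .
\]
The claim follows, because
\[
D'\cdot\beta'_\gamma=D\cdot\beta_\gamma-\sum m_j\,E_j\cdot\beta_\gamma\geq\Bigl(1-\frac{cd}{N}\Bigr)D\cdot\beta_\gamma\geq 0 .
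\]

Let $h=g\circ p$. As $E'$ is big on a very general fiber, $E'+mh^*H_Z$ is big for $m\gg0$. So the condition $h^*H_Z=1$ defines a compact base $\Lambda'$ of the face $\NM(X')\cap E'^{\perp}$, and $\beta'_\gamma\in\Lambda'$. Let $\gamma$ be an extreme point of $\Lambda$, and write $\beta'_\gamma$ as a convex combination of extreme points of $\Lambda'$ with positive weights. All of these points are sent to $\gamma$ by $h_*$, and one of them has $K_{X'}$-degree at most $-1$. Varying $\gamma$, we obtain infinitely many extreme points of $\Lambda'$ of $K_{X'}$-degree at most $-1$. They span extremal rays of $\NM(X')$, and they accumulate at a $K_{X'}$-negative class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion} and Corollary \ref{dlt}(2)]
Clearly (1) implies (2), and (2) implies (3) by Proposition \ref{construction}.

Suppose that (1) fails, and rename the offending model $X$. By Theorem \ref{main} it has a Cutkosky face. Condition (1) of Definition \ref{cutface} says that $N^1(X)$ is spanned by $f^*N^1(Z)$ and the components of $E$. So $N^1(Y)$ is spanned by $g^*N^1(Z)$ and the components of $E_Y$. Restricting an ample class to $F$, we see that $E_Y|_F$ is big. Together with condition (2), this shows that $X$ is of Cutkosky type.

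No surface is of Cutkosky type. For a threefold, $F$ is a curve with $\deg E|_F\geq 1$ and $\deg(K_F+E|_F)<0$. This says that $F\cong\mathbb{P}^1$ and that $E$ gives a rational section. Such data exist exactly when $X$ is ruled.

Finally, a $(K_X+\Delta)$-negative extremal ray of $\mathcal{C}$ is a $K_X$-negative extremal ray of $\NM(X)$. So Corollary \ref{dlt}(2) follows from $(*)$.
\end{proof}

\section{Accumulation of Faces}

The divisor $E$ in Proposition \ref{local} depends on $\alpha$. For threefolds we show that only finitely many such divisors occur as the class varies in a small ball.

\begin{lem} \label{sections}
Let $f\colon X\dashrightarrow Z$ be a fibration from a threefold to a surface, with a model $Y$. Let $U\subset N_1(X)$ be a compact set on which $K_f$ is negative. Only finitely many horizontal prime divisors on $Y$ are orthogonal to some nef class in $U$.
\end{lem}

\begin{proof}
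Since $\cF$ has rank one, $f$ is $\beta$-positive for every nef $\beta\in U$. Let $D$ be a horizontal prime divisor with $D\cdot\beta=0$ for such a $\beta$. Then $F\cong\mathbb{P}^1$, and Theorem \ref{weakpos}, applied to the strict transform of $D$ on a log resolution, gives $D\cdot F=1$.

Suppose that there are infinitely many such $D$. We use the notation from the proof of Lemma \ref{distance}. The integers $D\cdot\ell_j$ are bounded, so we may assume that they do not depend on $D$. Fix one member $D_0$ of the collection. Then $D-D_0$ is linearly equivalent to an integral vertical divisor, and as before the ratios $a_j/m_j$ depend only on $g(G_j)$. Since $D_0$ is a rational section, some $m_j$ over each $Q$ equals one. So the ratios are integers, and
\[
D\sim D_0+g^*P_D+(\text{$g$-exceptional divisors})
\]
for an integral divisor $P_D$ on $Z$.

The sheaf $\mathcal{W}=(g_*\cO_Y(D_0))^{**}$ is locally free of rank two. The equation of $D$ gives a section of $\mathcal{W}(P_D)$, and its zeros are isolated because $D$ has no vertical component. So $c_2(\mathcal{W}(P_D))\geq 0$. In terms of $N_D=c_1(\mathcal{W})+2P_D$, this reads
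\begin{equation} \label{chern}
N_D^2\geq c_1(\mathcal{W})^2-4c_2(\mathcal{W}).
\end{equation}

Away from finitely many fibers, the Wronskian $s\wedge s'\mapsto s\,d_{\cF}s'-s'd_{\cF}s$ defines a non-zero map $g^*\det\mathcal{W}(P_D)\to\cO_Y(K_{\cF}+2D)$. Pairing with the class $\beta$ orthogonal to $D$, we get
\[
N_D\cdot f_*\beta\leq K_f\cdot\beta .
\]
Fix a small ample $\Q$-divisor $A$ on $Z$ such that $K_f+f^*A$ is negative on $U$. Then $N_D+A$ is not pseudo-effective. By Riemann--Roch, either $(N_D+A)\cdot A\leq 0$ or $(N_D+A)^2\leq 0$. In view of \eqref{chern}, both alternatives bound $N_D\cdot A$ from above independently of $D$.

Thus the pseudo-effective classes $\Pi(D)=\Pi(D_0)+P_D$ have bounded degree, and $P_D$ takes finitely many values in $N^1(Z)$. Infinitely many of the $D$ therefore have the same image in $N^1(X)$, and so are orthogonal to a single nef $\beta\in U$. This contradicts Lemma \ref{degree}.
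\end{proof}

\begin{proof}[Proof of Theorem \ref{threefolds}]
Let $f$ be an $\alpha$-positive fibration. Nef classes satisfy the stated conditions for any choice of the $E_j$, so only the converse needs proof. If $\dim Z\leq 1$, it follows from Proposition \ref{local} with $v=\beta-\alpha$, after rescaling $\beta$ as in Lemma \ref{isolated}.

Suppose that $\dim Z=2$. Let $U$ be a closed ball around $\alpha$ on which $K_f$ is negative. Let $E_1,\dots,E_k$ be the prime divisors on $X$ that lie in $\mathcal{G}$ or occur in Lemma \ref{sections}. Take $\beta\in U$ with $f_*\beta$ nef and all $E_j\cdot\beta\geq 0$. Let $\beta_0$ be the last nef point on the segment from $\alpha$ to $\beta$. The fibration $f$ is $\beta_0$-positive, and the divisor that Proposition \ref{local} attaches to $\beta_0$ is a sum of some of the $E_j$. So $\beta_0+t\beta$ is nef for small $t>0$. Unless $\beta_0=\beta$, the class $(\beta_0+t\beta)/(1+t)$ lies further along the segment. Hence $\beta$ is nef.

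If $-K_X$ is big, every non-zero nef class is $K_X$-negative. Cover a compact base of $\NM(X)$ by the interiors of finitely many of the neighborhoods above. Impose all of the corresponding conditions, together with non-negativity on one ample prime divisor. The resulting convex cone contains $\NM(X)$ and agrees with it near every non-zero nef class. If it contained a class that is not nef, the segment from a non-zero nef class to that class would leave $\NM(X)$ at a non-zero point, which is impossible.
\end{proof}

\end{document}
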